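# The Ising model with free boundary conditions above four dimensions: Dirichlet limit, boundary decay and the pseudocritical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbour Ising model with free boundary conditions in every dimension $d\ge5$. In a Lipschitz domain of size $n$, at inverse temperature $\beta_c+s/n^2$, the rescaled two-point function converges to a Dirichlet resolvent for all $s$ below a threshold proportional to the first Dirichlet eigenvalue. At this threshold the susceptibility passes from order $n^2$ to order $n^{d-2}$, and it has order $n^{d/2}$ in a window of width $n^{-d/2}$. We also determine the critical half-space two-point function up to constants, for all pairs of points.

## 1. Introduction

Throughout, $d\ge5$, $[x]=1+|x|$ and $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$. For nearest-neighbour couplings $J\ge0$, let $G_J(x,y)=\langle\sigma_x\sigma_y\rangle_J$, with zero field and free boundary conditions. Write $G_{D,\beta}$ when $J=\beta$ on the set $E(D)$ of edges inside $D$ and $J=0$ elsewhere. Put $G_D=G_{D,\beta_c}$, $G=G_{\mathbb Z^d}$ and $G(x)=G(0,x)$. For $S\ni0$ let
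$$\varphi_\beta(S)=\beta\sum_{u\in S,\ v\notin S,\ v\sim u}G_{S,\beta}(0,u).$$

Let $g(x)=c_d|x|^{2-d}$ be the kernel of $(-\Delta)^{-1}$ on $\mathbb R^d$. For a bounded open set $\Omega$ with first Dirichlet eigenvalue $\lambda_1(\Omega)$, and for $a<\lambda_1(\Omega)$, let $g^a_\Omega$ be the Dirichlet kernel of $(-\Delta-a)^{-1}$. Set
$$\Omega_n=n\Omega\cap\mathbb Z^d,\qquad \chi_n(\beta)=\frac1{|\Omega_n|}\sum_{x,y\in\Omega_n}G_{\Omega_n,\beta}(x,y).$$

### Previous results

Camia, Jiang and Newman [CJN] assumed $G(x)\asymp[x]^{2-d}$ and proved that, for *some* large $M$,
$$G_{\Lambda_{Mn}}(x,y)\asymp[x-y]^{2-d}\qquad(x,y\in\Lambda_n).\tag{1}$$
Hence $\chi_n(\beta_c)\asymp n^2$ for cubes. They expected (1) to hold for every $M>1$.

Duminil-Copin and Panis [DP] proved the assumption for all $d\ge5$. They have also announced the exact full-space asymptotics $G\sim Ag$ [DP2], known earlier for large $d$ [S]; see also [R] on rotational invariance. We reprove these asymptotics along the way and do not claim them as new.

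A sharp half-space upper bound for the Ising model is singled out as missing in [EGPS]. For percolation counterparts, see [CH, PS].

Liu, Park and Slade [LPS, Conjecture 6] conjecture that, with free boundary conditions, the critical window of the torus reappears at a pseudocritical point $\beta_c+\mathrm{const}\cdot n^{-2}$. This is known for the hierarchical $|\varphi|^4$ model [MPS].

### New results

**Theorem 1.** There are constants $A,\kappa\in(0,\infty)$, depending only on $d$, with the following property. Let $\Omega$ be a bounded connected Lipschitz domain, let $s<s_*:=\lambda_1(\Omega)/\kappa$, and let $\beta=\beta_c+s/n^2$.

(a) If $x_n/n$ and $y_n/n$ stay in a compact subset of $\Omega$ and $|x_n-y_n|\to\infty$, then
$$G_{\Omega_n,\beta}(x_n,y_n)=(1+o(1))\,A\,n^{2-d}\,g_\Omega^{\kappa s}(x_n/n,y_n/n).$$

(b) $n^{-2}\chi_n(\beta)\to X(s):=A|\Omega|^{-1}\iint g_\Omega^{\kappa s}(x,y)\,dx\,dy$.

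(c) The variables $n^{-(d+2)/2}\sum_{x\in\Omega_n}f(x/n)\sigma_x$, $f\in C(\overline\Omega)$, converge jointly in law to the centred Gaussian field with covariance $Ag_\Omega^{\kappa s}$.

Taking $s=0$ and $\Omega=(-M,M)^d$ gives (1) for every $M>1$. Part (c) identifies the limiting field whose existence is assumed in [CJN, Theorem 2].

**Theorem 2.** Let $H=\{x\in\mathbb Z^d:x_1\ge1\}$. For all $x,y\in H$,
$$G_H(x,y)\asymp\frac1{[x-y]^{d-2}}\min\Big\{1,\frac{x_1y_1}{[x-y]^2}\Big\}.$$
Moreover, $\sup_n\varphi_{\beta_c}(\Lambda_n)<\infty$.

**Theorem 3.** For $\Omega$ as in Theorem 1 and large $n$, define $\beta_n^*$ by $\chi_n(\beta_n^*)=n^{d/2}$. Then
$$\beta_n^*=\beta_c+\frac{\lambda_1(\Omega)+o(1)}{\kappa n^2},\qquad 
\chi_n(\beta)\asymp\frac1{\beta_n^*-\beta+n^{-d/2}}\quad(\beta_c\le\beta\le\beta_n^*).$$
For fixed $L>1$, the set $\{\beta:L^{-1}\le n^{-d/2}\chi_n(\beta)\le L\}$ is an interval of length $\asymp n^{-d/2}$. For fixed $s>s_*$, we have $\chi_n(\beta_c+s/n^2)\asymp n^{d-2}$.

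So the range of $s$ in Theorem 1 is optimal. Theorem 3 gives the shift and window width predicted in [LPS], and it identifies the constant in the shift. We do not obtain their conjectured profile inside the window, and we do not treat $d=4$.

**Method.** Section 3 bounds the half-space function by weakly coupling two half-spaces. This yields a Lipschitz estimate for inhomogeneous couplings (Section 4), and then a factorisation of the derivative of $G_J$ in a coupling (Section 5). Scaling limits therefore satisfy the resolvent equation (Section 6). The free boundary is recovered as a limit of soft walls (Section 7).

## 2. Tools

### 2.1 Known facts

Write $\langle f;f'\rangle$ for a covariance, and define $U_4$ by
$$\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle_J=G_J(x,u)G_J(y,v)+G_J(x,v)G_J(y,u)+U_4(x,y,u,v).$$
For an edge $uv$, the left side is $\partial G_J(x,y)/\partial J_{uv}$.

**(F1)** (Griffiths.) $G_J$ increases with $J$, and $G_J(v,y)\ge\tanh(J_{uv})G_J(u,y)$.

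**(F2)** [FSS; DP, Section 1.2] $G(x)\asymp[x]^{2-d}$. For $\beta<\beta_c$ there is $S\ni0$ of diameter at most $C(\beta_c-\beta)^{-1/2}$ with $\varphi_\beta(S)<1/2$.

**(F3)** [AF, FSS] For $\beta_c\le\beta\le2\beta_c$, the spontaneous magnetisation satisfies $m^*(\beta)\le C(\beta-\beta_c)^{1/2}$. In particular the critical Gibbs state is unique. The infrared bound gives
$$\sum_{x,y\in\Lambda_N}G_{\mathbb Z^d,\beta}(x,y)\le m^*(\beta)^2|\Lambda_N|^2+CN^{d+2}.$$

**(F4)** [FILS, MMS] The critical state is reflection positive in the planes $x_i=k/2$ and $x_i\pm x_j=k$, $k\in\mathbb Z$. If such a reflection $\theta$ preserves $D$, and $x,y$ lie on the same side of the plane, then $G_D(x,y)\ge G_D(x,\theta y)$.

**(F5)** (Lebowitz and tree bounds [A].)
$$0\le-U_4(x_1,\dots,x_4)\le2\sum_z\prod_{i=1}^4G_J(x_i,z).$$
Also, the $2k$-point function differs from its Wick sum by at most $C_k\sum|U_4|\,\mathcal W$. Here the sum is over choices of four of the points, and $\mathcal W$ is the Wick sum of the others [A, Proposition 12.1].

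**(F6)** (Aizenman–Graham [AG].) For finite $D$, $\beta\le2\beta_c$ and $\mathsf G=G_{D,\beta}$,
$$|U_4(x,y,u,v)|\le C\sum_{\substack{a,b\in D\\a\sim b}}\langle\sigma_x\sigma_y;\sigma_a\sigma_b\rangle\,\mathsf G(b,u)\mathsf G(b,v)+C\,\mathsf G(x,y)\sum_{z\in\{x,y\}}\mathsf G(z,u)\mathsf G(z,v).$$

We often use $\sum_z[x-z]^{2-d}[z-y]^{2-d}\le C[x-y]^{4-d}$. With (F5), this lets us pass derivative formulas to infinite volume, in integrated form, by dominated convergence.

### 2.2 Random currents

On a finite graph, a current $\mathbf n$ assigns nonnegative integers to the edges and has weight $\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$. Its sources are the vertices of odd total degree. Let $Z^{xy}[\mathcal A]$ be the weight of the currents in $\mathcal A$ with sources $\{x\}\triangle\{y\}$, divided by the weight of all sourceless currents. Its total mass is $G_J(x,y)$.

Let $\mathbf P^{xy}$ and $\mathbf P^\emptyset$ be the normalised measures, and let $\mathbf P^{xy,uv}$ denote a product. For two currents, connections refer to $\mathbf n_1+\mathbf n_2$.

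*Switching* [A, ADS]. On the event that $u\leftrightarrow v$ within an edge set $F$, one may add $\{u\}\triangle\{v\}$ modulo 2 to the sources of both currents. This preserves the total weight, the sum $\mathbf n_1+\mathbf n_2$, and both currents off $F$. In particular,
$$\mathbf P^{xy,\emptyset}[z\leftrightarrow x]=\frac{G_J(x,z)G_J(z,y)}{G_J(x,y)},\tag2$$
$$U_4(x,y,u,v)=-2G_J(u,x)G_J(v,y)\,\mathbf P^{ux,vy}[u\leftrightarrow v].\tag3$$

*Folded switching* [ADTW, DP]. Let $F$ be a set of edges on one side of a plane, and suppose each $e\in F$ has the same coupling as its mirror image $\bar e$. Call $e\in F$ *fold-open* if $\mathbf n_e+\mathbf n_{\bar e}>0$. On the event that a fold-open path joins $z$ to a vertex of the plane, one may add $\{z,\bar z\}$ to the sources of $\mathbf n$ without changing the total weight.

Indeed, label the $\mathbf n_e+\mathbf n_{\bar e}$ units, and move the first unit to the other side on each edge of a chosen path. No symmetry is needed outside $F\cup\bar F$.

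The next lemma is a form of the Simon–Lieb inequality.

**Lemma 4.** Let $F$ be an edge set and $J^F=J1_F$. For $uv\notin F$,
$$Z^{xy}[\mathbf n_{uv}\ge1,\ x\leftrightarrow u\text{ in }F]\le G_{J^F}(x,u)J_{uv}G_J(v,y).\tag4$$
Consequently,
$$Z^{xy}[x\not\leftrightarrow y\text{ in }F]\le\sum_{(u,v):\,uv\notin F}G_{J^F}(x,u)J_{uv}G_J(v,y).\tag5$$
For $J'\le J$, in finite or infinite volume, we have the entrywise matrix inequality
$$G_J\le G_{J'}+G_{J'}(J-J')G_J.\tag6$$

*Proof.* Bound $1[\mathbf n_{uv}\ge1]$ by $\mathbf n_{uv}$ and remove one unit from $uv$. This gives a factor $J_{uv}$ and adds $\{u,v\}$ to the sources. Add an independent sourceless current on $F$, enlarge the event to a connection in the sum, and switch $x,u$. This proves (4).

For (5), consider the first edge outside $F$ on a path from $x$ to $y$.

Switching also gives $Z^{xy}[x\leftrightarrow y\text{ in }F]\le G_{J^F}(x,y)$. Adding this to (5) gives (6) for $J'=J^F$. In general, split each edge into parallel edges with couplings $J'$ and $J-J'$. Infinite volume follows by monotone convergence. ∎

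**Lemma 5.** If $J\le\beta<\beta_c$ on $E(z+\Lambda_r)$ and $y\notin z+\Lambda_r$, then
$$G_J(z,y)\le Ce^{-cr\sqrt{\beta_c-\beta}}\max_{v\in z+\Lambda_r}G_J(v,y).$$

*Proof.* Iterate (6), with $J'$ the restriction of $J$ to a translate of the set in (F2). Each step gains a factor $1/2$ and moves by at most $C(\beta_c-\beta)^{-1/2}$. ∎

### 2.3 Differences of the full-space function

Let $\nabla_wf(x)=f(x+w)-f(x)$ and $\Delta_wf(x)=\nabla_w^2f(x-w)$. For $k\ge0$ and $y\in\mathbb Z^{d-1}$, put
$$\delta(k,y)=G((k,y))-G((k+1,y)),\qquad\Phi(k)=\sum_y\delta(k,y).$$

**Lemma 6.** Let $w=\pm e_i$ or $w=\pm e_i\pm e_{i'}$ with $i\ne i'$. For $x\cdot w\ge0$ and $j\le3$,
$$|\nabla_w^jG(x)|\le C(1+x\cdot w)^{2-d-j}.\tag7$$
Moreover,
$$0\le\delta(k,y)\le C(k+1)[(k,y)]^{-d},\tag8$$
and $\Phi$ is bounded and nonincreasing.

*Proof.* We use the standard transfer operator. Let $\theta$ be the reflection in $x\cdot w=0$. On finitely supported functions on $\{x\cdot w\ge0\}$, the form $(1_a,1_b)=G(b-\theta a)$ is nonnegative by (F4).

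Translation $T$ by $w$ is symmetric for this form. It is nonnegative by reflection positivity in the plane $x\cdot w=-|w|^2/2$. It is a contraction, by iterating $\|Tf\|^2\le\|f\|\|T^2f\|$ and using that $\|T^kf\|$ is bounded.

Write $x=b+kw$ with $0\le b\cdot w<|w|^2$, and let $l=\lfloor k/3\rfloor$. Then
$$|\nabla_w^jG(x)|=|(1_0,T^k(T-1)^j1_b)|\le\|T^l1_0\|\,\|T^l1_b\|\sup_{0\le t\le1}t^{k-2l}(1-t)^j.$$
Since $\|T^l1_b\|^2=G(b-\theta b+2lw)\le C(1+l)^{2-d}$, this proves (7).

Positivity in (8) follows from (F4). If $k\ge\|y\|_\infty/2$, the upper bound follows from (7). Otherwise we may assume that the second coordinate of $(k,y)$ equals $\|y\|_\infty$. For any $f$ that is even in $x_1$,
$$\begin{aligned}f((k,y))-f((k+1,y))&=-\tfrac12\sum_{|j|\le k}\Delta_{e_1}f((j,y)),\\ 2\Delta_{e_1}f(x)&=\Delta_{e_2+e_1}f(x)+\Delta_{e_2-e_1}f(x)-\Delta_{e_2}f(x+e_1)-\Delta_{e_2}f(x-e_1).\end{aligned}\tag9$$
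For $f=G$ and $x=(j,y)$, each term on the last right side is $O([y]^{-d})$ by (7). This proves (8), and hence $\Phi\le C$.

Finally, take $w=e_1$, and let $f$ be the $\ell^2$-normalised indicator of a large cube in $\{x_1=0\}$. Then $(f,T^k(1-T)f)$ is nonincreasing in $k$. It tends to $\Phi(k)$ as the cube grows. ∎

## 3. The half-space upper bound

Let $L_k=\{x:x_1=k\}$, and let $\bar x$ be the reflection of $x=(x_1,x_\perp)$ in $L_0$. For $x,y\in H$ set
$$Q(x,y)=G(x,y)-G(x,\bar y)=\sum_{k=|x_1-y_1|}^{x_1+y_1-1}\delta(k,x_\perp-y_\perp),$$
and put $Q(x,y)=0$ for $y\notin H$. Lemma 6 gives
$$\sum_{u\in L_j}Q(x,u)\le Cj,\qquad Q(x,u)\le Cu_1[x-u]^{1-d}.\tag{10}$$

The random set in the next proof, and the estimate (12), come from [DP]. The bound $G_H\ge Q$ is the half-space form of the reflection inequality of [CJN].

**Lemma 7.** We have $G_H\ge Q$. For every $J\le\beta_c$, $x\in H$ and $y\in\mathbb Z^d$,
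$$G_J(x,y)\le CQ(x,y)+C\sum_{u\in H}\sum_{v\sim u}Q(x,u)\,u_1^{2-d}\,G_J(v,y).\tag{11}$$

*Proof.* Consider critical currents in a large box $\Lambda_N$, and temporarily let $G$ and $Q$ refer to this box. Fold all edges that meet $H$. Let $S$ be the set of vertices of $H\cap\Lambda_N$ with no fold-open path to $L_0$.

For $x,u\in H$, folded switching gives $Z^{xu}[x\notin S]=G(\bar x,u)$. The event $\{S=T\}$ forces zero current on the edges leaving $T$, and it does not constrain the current inside $T$. Hence $Z^{xu}[S=T]=\mathbf P^\emptyset[S=T]\,G_T(x,u)$ when $x\in T$. Therefore
$$\mathbf E^\emptyset[1_{x\in S}G_S(x,u)]=Q(x,u),\qquad\mathbf P^\emptyset[x\notin S]=G(x,\bar x).$$
In particular $Q\le G_H$. Next,
$$\mathbf E^\emptyset[1_{x\in S,\,v\notin S}G_S(x,u)]=Z^{xu}[x\in S,\ v\notin S]\le Q(x,u)G(v,\bar v).\tag{12}$$
The inequality is trivial for $v\in L_0$. For $v\in H$, condition on the fold-open cluster $\mathcal C$ of $x$. Off $\mathcal C\cup\bar{\mathcal C}$, the current is sourceless on a symmetric subgraph. The probability that $v$ is joined to $L_0$ there is at most $G(v,\bar v)$, by folded switching and (F1).

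Let $J$ be supported in $\Lambda_N$. When $x\in S$, (6) gives
$$G_J(x,y)\le G_S(x,y)+\beta_c\sum_{u\in S,\ v\notin S,\ v\sim u}G_S(x,u)G_J(v,y).$$
Multiply by $1_{x\in S}$, take expectations and let $N\to\infty$. Since $\sup_{x\in H}G(x,\bar x)<1$ and $G(v,\bar v)\le Cu_1^{2-d}$, we obtain (11). General $J$ follow by monotone convergence. ∎

**Proposition 8.** $\displaystyle\sup_{x\in H}\sum_{y\in L_1}G_H(x,y)<\infty$.

*Proof.* Fix $\beta\in[\beta_c/2,\beta_c)$. For $0\le t\le\beta_c/2$, put coupling $t$ on the edges between $L_0$ and $L_1$, and $\beta$ elsewhere. Call the two-point function $G_t$, and let
$$h_t(x)=\sum_{y\in L_0\cup L_1}G_t(x,y),\qquad\zeta(t)=h_t(0)=h_t(e_1)\ge1.$$
The function $h_t$ depends only on $x_1$ and is symmetric under $x_1\mapsto1-x_1$. It is bounded because $\beta<\beta_c$. Summing (11) over $y$ and using (10) gives
$$\|h_t\|_\infty\le C+C\sum_{j\ge1}j^{3-d}\max_{|i-j|\le1}h_t(ie_1).$$
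Since $d\ge5$, there is $j_0=j_0(d)$ such that the terms $j>j_0$ contribute at most $\frac12\|h_t\|_\infty$. The other terms contribute at most $C\zeta(t)$, by (F1). Thus $\|h_t\|_\infty\le C\zeta(t)$, uniformly in $\beta$ and $t$.

By the symmetries of the couplings and the tree bound,
$$\zeta'(t)=\frac12\sum_{x,y\in L_0\cup L_1}\langle\sigma_x\sigma_y;\sigma_0\sigma_{e_1}\rangle_t\ge\zeta(t)^2-\sum_zh_t(z)^2G_t(0,z)G_t(e_1,z)\ge\zeta(t)^2\,(1-Cb(t)).$$
Here $b(t)$ is the sum $\sum_zG_t(0,z)G_t(e_1,z)$ evaluated with $\beta=\beta_c$.

We claim that $b(t)\to0$ as $t\to0$. Each term is at most $C[z]^{4-2d}$, so it suffices to treat a fixed $z$. Let $a\in\{0,e_1\}$ lie on the other side of the weak edges from $z$. Bound $G_t(a,z)$ by the correlation in $\Lambda_R$ with plus boundary conditions. As $t\to0$ this correlation factorises, so its limit is at most $\langle\sigma_z\rangle^+_{\Lambda_R,\beta_c}$. That tends to $0$ as $R\to\infty$, by (F3). The claim follows.

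So $\zeta'\ge\zeta^2/2$ on an interval $[0,t_0]$ that does not depend on $\beta$. Integrating gives $1/\zeta(0)\ge t_0/2$, and hence $\|h_0\|_\infty\le C$. For $x\in H$ we have $h_0(x)=\sum_{y\in L_1}G_{H,\beta}(x,y)$. Let $\beta\uparrow\beta_c$. ∎

Applying Proposition 8 to each face of a cube gives $\sup_n\varphi_{\beta_c}(\Lambda_n)<\infty$.

**Proposition 9.** For $x,y\in H$,
$$G_H(x,y)\le Cx_1[x-y]^{1-d}.\tag{13}$$
If $H',H''$ are coordinate half-spaces and $x,y\in D\subset H'\cap H''$, then
$$G_D(x,y)\le C\,a\,b\,[x-y]^{-d},\tag{14}$$
where $a=\operatorname{dist}(x,\mathbb Z^d\setminus H')$ and $b=\operatorname{dist}(y,\mathbb Z^d\setminus H'')$.

*Proof. Step 1: for $y\in L_1$, $G_H(x,y)\le C[x-y]^{1-d}$.*

Apply (11) to $G_H$. By (10), the first term is at most $Cx_1^{1-d}$.

For $u_1\le x_1/2$, we have $Q(x,u)\le Cu_1x_1^{1-d}$. Also $\sum_{v\in L_j}G_H(v,y)\le C$, by Proposition 8 and translation invariance. These $u$ contribute at most $Cx_1^{1-d}\sum_jj^{3-d}$.

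The remaining $u$ contribute at most $Cx_1^{2-d}[x-y]^{4-d}\le Cx_1^{1-d}$, by (F2). Hence $G_H(x,y)\le Cx_1^{1-d}$.

Now let $f(w)=G_H((x_1,w),(1,0))$. The reflections in (F4) that preserve $H$ give the usual monotonicity: $f(w)\le f(w')$ whenever $\|w'\|_1\le\|w\|_\infty$. Since $\sum f\le C$, we get $f(w)\le C[w]^{1-d}$. The two bounds together prove Step 1.

*Step 2: proof of (13).* Let $H_k=\{z:z_1\ge k\}$. For $1\le k<x_1$, (6) gives
$$G_{H_k}(x,y)-G_{H_{k+1}}(x,y)\le\beta_c\sum_{u\in L_{k+1}}G_{H_{k+1}}(x,u)\,G_{H_k}(u-e_1,y).$$
For each $u$, one of $|x-u|$ and $|u-y|$ is at least $|x-y|/2$. Bound the corresponding factor by Step 1, and sum the other by Proposition 8. The result is at most $C[x-y]^{1-d}$. Step 1 gives the same bound for $G_{H_{x_1}}(x,y)$. Summing over $k$ proves (13).

*Step 3: proof of (14).* We may take $D$ finite and $x\ne y$. For $\beta<\beta_c$, Lemma 5 around $z$ and (13) give
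$$G_{D,\beta}(x,z)\le Ca[x-z]^{1-d}e^{-c|x-z|\sqrt{\beta_c-\beta}},$$
and similarly for $y$. Since $\sum_z[x-z]^{1-d}[z-y]^{1-d}\le C[x-y]^{2-d}$, the Lebowitz bound yields
$$\partial_\beta G_{D,\beta}(x,y)\le Cab\,[x-y]^{2-d}e^{-c|x-y|\sqrt{\beta_c-\beta}}.$$
Integrating over $0\le\beta\le\beta_c$ gains a factor $C|x-y|^{-2}$. ∎

Together with (F2), this proves the upper bound in Theorem 2.

## 4. A Lipschitz estimate

Let $\mathsf N$ be the adjacency matrix of $\mathbb Z^d$.

**Lemma 10.** There is $c_0>0$ with the following property. Let $R\ge2$, and suppose $J$ equals a constant $\beta\le\beta_c+c_0R^{-2}$ on $E(x+\Lambda_{R+1})$. Then for $x'\sim x$ and $y\notin x+\Lambda_{R+1}$,
$$|G_J(x',y)-G_J(x,y)|\le\frac CR\max_{v\in x+\Lambda_{R+1}}G_J(v,y).$$

*Proof.* We may work in finite volume, with $x=0$ and $x'=e_1$. Let $B=\Lambda_R\cap H$, and let $B'$ be its mirror image in the plane $x_1=1/2$. Subdivide each edge between $B$ and $B'$ into two edges of coupling $\tilde\beta$, where $\tanh^2\tilde\beta=\tanh\beta$. Correlations of the original spins are unchanged.

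Fold $E(B)$ and the new edges that meet $B$. If a fold-open path joins $e_1$ to the plane, switching moves the source $e_1$ to $0$. Otherwise, a current path from $e_1$ to $y$ first leaves $B$ along an original edge starting in
$$\Sigma=\{u\in B:\|u\|_\infty=R\}.$$
By (4) and the mirror argument, it suffices to show that $\phi(z):=\sum_{u\in\Sigma}G_{B,\beta}(z,u)$ satisfies $\phi(e_1)\le C/R$.

Let $\phi_c$ be this function at $\beta_c$. Proposition 8 gives $\phi_c\le C$, and (14) gives $\phi_c(e_1)\le CR^{d-1}R^{-d}$. This settles the case $\beta\le\beta_c$.

For $\beta>\beta_c$, (6) gives $\phi\le\phi_c+c_0R^{-2}G_B\mathsf N\phi$ on $B$. The row sums of $G_B$ are at most $CR^2$, so $\phi\le C$ if $c_0$ is small. The row sum at $e_1$ is at most $CR$, by (13). Hence $\phi(e_1)\le C/R$. ∎

## 5. Factorisation of the derivative

Step 1 below adapts the mixing argument of Aizenman and Duminil-Copin [ADC]. Step 2 follows the localisation idea of Panis [P]. Those works treat homogeneous couplings on $\mathbb Z^d$. Lemma 10 lets us handle inhomogeneous and slightly supercritical ones.

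**Proposition 11.** There is $q=q(d)\in[0,1]$ with the following property. Suppose that:

- $J_n\le2\beta_c$, and $G_n:=G_{J_n}$ satisfies $G_n(u,v)\le K[u-v]^{2-d}$ for all $n,u,v$;
- for each $R$ and all large $n$, $J_n$ equals a constant $\beta_n$ on $E(\Lambda_R)$, where $\beta_n\to\beta_c$;
- $x_n/n$ and $y_n/n$ converge to distinct nonzero limits.

Then for $e\sim0$,
$$\langle\sigma_{x_n}\sigma_{y_n};\sigma_0\sigma_e\rangle_{J_n}=2q\,G_n(0,x_n)G_n(0,y_n)+o(n^{4-2d}).$$

*Proof.* Write $x=x_n$ and $y=y_n$. Restricting $J_n$ to a sufficiently large box, we may assume it has finite support. Pass to a subsequence along which $n^{d-2}G_n(0,x)$ and $n^{d-2}G_n(0,y)$ converge.

Lemma 10, with $R$ fixed but arbitrarily large, shows that these limits do not change if $0$ is replaced by any fixed $u$. If one of the limits is zero, the Lebowitz bound proves the claim. So assume both are positive. Then
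$$G_n(u,x)/G_n(0,x)\to1\quad\text{for each fixed }u,\tag{15}$$
and likewise for $y$. By (3), it remains to show that $\mathbf P_n^{0x,ey}[0\not\leftrightarrow e]$ has a *universal* limit, meaning one that is the same for all such sequences.

Call an event *local* if it depends only on which edges of a fixed finite set $F$ carry current. The spin measures converge locally to the unique critical state. Moreover,
$$Z^{0u}[\mathbf n=0\text{ on }F]=\Big\langle\sigma_0\sigma_u\prod_{ab\in F}e^{-J_{ab}\sigma_a\sigma_b}\Big\rangle_J.$$
By inclusion–exclusion, for fixed $u$ and local $\mathcal A$, the probability $\mathbf P_n^{0u}[\mathcal A]$ has a universal limit $p_u(\mathcal A)$. The case $u=0$ is the sourceless measure.

*Step 1: $\mathbf P_n^{0x}[\mathcal A]$ has a universal limit for local $\mathcal A$.*

Let $I_u$ be the indicator that $u\leftrightarrow x$ without using $F$. Switching off $F$ gives
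$$\mathbf E_n^{0x,\emptyset}[1_{\mathcal A}(\mathbf n_1)I_u]=\frac{G_n(0,u)G_n(u,x)}{G_n(0,x)}\,\mathbf E_n^{0u,ux}[1_{\mathcal A}(\mathbf n_1)I_u].\tag{16}$$
Applying (5) to the second current and using (15),
$$\limsup_n\mathbf P_n^{0u,ux}[I_u=0]\le C_F[u]^{2-d}.\tag{17}$$

We also use the following inequality from [ADC]:
$$\mathbf P^{0u,ux}[v\leftrightarrow u]\le\mathbf P^{0u,\emptyset}[v\leftrightarrow u]+\mathbf P^{\emptyset,ux}[v\leftrightarrow u].$$
To check it, condition on the cluster of $v$. The three complementary probabilities are $\mathbf E^{\emptyset,\emptyset}$ of $\alpha\alpha'$, $\alpha$ and $\alpha'$. Here $\alpha,\alpha'\in[0,1]$ are the factors by which $G_n(0,u)$ and $G_n(u,x)$ decrease when the cluster is deleted. Now use $1-\alpha\alpha'\le(1-\alpha)+(1-\alpha')$.

Combining this inequality with switching, (2) and (15) gives
$$\limsup_n\mathbf E_n^{0x,\emptyset}[I_uI_v]\le G(u-v)\,\big(G(u)+G(v)\big).\tag{18}$$

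Let $\nu$ be the average of the uniform laws on $k$ lattice annuli $\{r_i\le|u|\le2r_i\}$, and put $Y=\sum_u\nu(u)I_u/G(u)$. By (18),
$$\limsup_n\mathbf E_n^{0x,\emptyset}[Y^2]\le\sum_{u,v}\nu(u)\nu(v)\Big(\frac{G(u-v)}{G(u)}+\frac{G(u-v)}{G(v)}\Big).$$
Pairs in the same annulus contribute at most $C/k$, by (F2). For fixed $u$, the bracket tends to $1$ as $v\to\infty$, by (8) and (F2).

Given $\varepsilon>0$, choose $k$ large and then $r_1\ll\dots\ll r_k$. We can arrange that the last sum is at most $1+\varepsilon$, and that the bound in (17) is at most $\varepsilon$ on the support of $\nu$. By (16) and (17),
$$\limsup_n\Big|\mathbf E_n^{0x,\emptyset}[1_{\mathcal A}Y]-\sum_u\nu(u)p_u(\mathcal A)\Big|\le\varepsilon.$$
Taking $\mathcal A$ to be the sure event gives $\limsup_n\mathbf E_n^{0x,\emptyset}[(Y-1)^2]\le3\varepsilon$. Hence
$$\limsup_n\Big|\mathbf P_n^{0x}[\mathcal A]-\sum_u\nu(u)p_u(\mathcal A)\Big|\le\varepsilon+\sqrt{3\varepsilon}.$$
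Since $\nu$ depends only on $d$, $F$ and $\varepsilon$, Step 1 follows. The same argument applies to $\mathbf P_n^{ey}$.

*Step 2: localisation.*

For a vertex set $T$, let $\Psi_n(T)\in[0,1]$ be the factor by which $G_n(e,y)$ decreases when all edges meeting $T$ are deleted. Let $\mathcal C$ be the cluster of $0$, and let $\mathcal C_R$ be its cluster within $\Lambda_R$. Conditioning on $\mathcal C$ gives
$$\mathbf P_n^{0x,ey}[0\not\leftrightarrow e]=\mathbf E_n^{0x,\emptyset}[\Psi_n(\mathcal C)].$$

For fixed finite $T$, let $\mathcal A_T$ be the event that no edge meeting $T$ carries current. Then $\Psi_n(T)=\mathbf P_n^{ey}[\mathcal A_T]/\mathbf P_n^\emptyset[\mathcal A_T]$, and the denominator has a positive limit. By Step 1, $\mathbf E_n^{0x,\emptyset}[\Psi_n(\mathcal C_R)]$ has a universal limit for each $R$.

By (6),
$$0\le\mathbf E_n^{0x,\emptyset}[\Psi_n(\mathcal C_R)-\Psi_n(\mathcal C)]\le Cn^{d-2}\sum_z[z]^{2-d}[z-y]^{2-d}\,\mathbf P_n^{0x,\emptyset}[z\in\mathcal C\setminus\mathcal C_R].$$
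By (2), the probability is at most $Cn^{d-2}[z]^{2-d}[z-x]^{2-d}$. Fix $\eta>0$ with $|x|,|y|\ge2\eta n$. The terms $|z|>\eta n$ contribute at most $C[x-y]^{4-d}=o(1)$. The terms $\sqrt R<|z|\le\eta n$ contribute at most $CR^{(4-d)/2}$.

For $|z|\le\sqrt R$, switching $0,z$ and applying (5) gives
$$\mathbf P_n^{0x,\emptyset}[z\in\mathcal C\setminus\mathcal C_R]\le\frac{G_n(z,x)}{G_n(0,x)}\,Z^{0z}[0\not\leftrightarrow z\text{ in }E(\Lambda_R)]\le CR^{d-1}R^{4-2d}.$$
These terms contribute at most $CR^{4-d}$. Letting $n\to\infty$ and then $R\to\infty$ gives a universal limit $q$. By lattice symmetry it does not depend on $e$. ∎

## 6. The resolvent equation

Put $\mu=2dq$. Let $U$ be $\mathbb R^d$ or a bounded open set with $|\partial U|=0$, and let $I$ be a compact interval. For $t\in I$, suppose $J_n^t=\beta_c+t/n^2$ on $E(U_n)$, while elsewhere $J_n^t$ is at most $\beta_c$ and independent of $t$. Set
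$$\Gamma_n^t(x,y)=n^{d-2}G_{J_n^t}(\lfloor nx\rfloor,\lfloor ny\rfloor).$$

**Proposition 12.** Suppose $G_{J_n^t}(u,v)\le K[u-v]^{2-d}$ uniformly. Then every subsequence of $\Gamma_n$ has a further subsequence that converges locally uniformly on $I\times\{(x,y)\in U^2:x\ne y\}$. Each limit is continuous and satisfies
$$\Gamma^t(x,y)-\Gamma^{t'}(x,y)=\mu\int_{t'}^t\!\int_U\Gamma^\tau(x,z)\Gamma^\tau(z,y)\,dz\,d\tau.\tag{19}$$
If $U$ is bounded, two solutions of (19) that are uniformly $O(|x-y|^{2-d})$ and agree at one time agree on $I$.

*Proof.* Lemma 10, with $R$ a small multiple of $n$, gives asymptotic equicontinuity in $x$ and $y$. The Lebowitz bound gives equicontinuity in $t$. So Arzelà–Ascoli applies.

We have
$$\partial_t\Gamma_n^t(x,y)=n^{d-4}\sum_{uv\in E(U_n)}\langle\sigma_{\lfloor nx\rfloor}\sigma_{\lfloor ny\rfloor};\sigma_u\sigma_v\rangle_{J_n^t}.$$
Write this as an integral over $z$, with $u=\lfloor nz\rfloor$ and $v=u+e_i$, $1\le i\le d$. For $z\in U\setminus\{x,y\}$, Proposition 11 shows that the integrand tends to $\mu\Gamma^t(x,z)\Gamma^t(z,y)$. For $z\notin\overline U$ it eventually vanishes. It is dominated by $C|x-z|^{2-d}|z-y|^{2-d}$, which is integrable. This proves (19).

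On bounded $U$, the norm $\|\Gamma\|=\sup|x-y|^{d-2}|\Gamma(x,y)|$ satisfies $\|\Gamma\Gamma'\|\le C_U\|\Gamma\|\|\Gamma'\|$ under composition. Uniqueness follows from Gronwall's lemma. ∎

**Proposition 13.** We have $\mu>0$. There is $A\in(0,\infty)$ such that, with $\kappa=A\mu$, the following holds for every $m\ge0$. Locally uniformly in $x\ne0$,
$$n^{d-2}G_{\mathbb Z^d,\,\beta_c-m/n^2}(0,\lfloor nx\rfloor)\to A(-\Delta+\kappa m)^{-1}(0,x).$$
In particular $G(x)\sim Ag(x)$.

*Proof.* Take a subsequence along which the left side converges for all $m\ge0$, with limit $\gamma_m(x)$. By (19), (F2) and Lemma 5,
$$\partial_m\gamma_m=-\mu\,\gamma_m*\gamma_m,\qquad\gamma_m(x)\le C|x|^{2-d}e^{-c\sqrt m|x|},\qquad\gamma_0(x)\ge c|x|^{2-d}.$$
The two bounds show that $\gamma_m$ depends on $m$, so $\mu>0$.

For $m>0$, the Fourier transform is real and solves $\partial_m\hat\gamma_m(p)=-\mu\hat\gamma_m(p)^2$. Since $\hat\gamma_m(0)\to\infty$ as $m\downarrow0$, we get $\hat\gamma_m(0)=1/(\mu m)$.

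So $\mu m\gamma_m$ is a probability density with the symmetries of the cube. Its $k$-th moments are $O(m^{-k/2})$. Hence
$$\mu m\,\hat\gamma_m(p)=1-v_m|p|^2+O(|p|^4m^{-2}),\qquad0\le v_m\le C/m.$$
In particular the solution of the differential equation is nonzero, so $\hat\gamma_m(p)=1/(\mu m+\psi(p))$ for some $\psi(p)$. Therefore
$$\psi(p)=\lim_{m\to\infty}\mu m\big(1-\mu m\hat\gamma_m(p)\big)=|p|^2\lim_{m\to\infty}\mu mv_m.$$
The last limit is positive by the Riemann–Lebesgue lemma. Call it $1/A$. This identifies $\gamma_m$ for $m>0$, and for $m=0$ by continuity.

It remains to show that $A$ does not depend on the subsequence. By (8) and dominated convergence, along the subsequence,
$$\frac1n\sum_{k=n}^{2n-1}\Phi(k)\to A\int_{\mathbb R^{d-1}}\big(g((1,y))-g((2,y))\big)\,dy=\frac A2.$$
Since $\Phi$ is monotone, $A=2\lim_k\Phi(k)$. ∎

**Proof of the lower bound in Theorem 2.** Let $f=G-Ag$, so that $f=o(|x|^{2-d})$. In a cone $x\cdot w\ge c|x|$, (7) gives $\nabla_w^jf=O(|x|^{2-d-j})$ for $j\le3$. For any function $h$,
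$$|\nabla_wh(x)|\le\frac2\ell\max|h|+\ell\max|\nabla_w^2h|,$$
with maxima over $x,x+w,\dots,x+\ell w$. Take $\ell=\lfloor\varepsilon|x|\rfloor$ with $\varepsilon$ arbitrarily small, first for $h=f$ and then for $h=\nabla_wf$. This gives $\nabla_w^jf=o(|x|^{2-d-j})$ in the cone, for $j=1,2$.

Repeating the proof of (8) for $f$, using (9), gives
$$f((k,y))-f((k+1,y))=o\big((k+1)|(k,y)|^{-d}\big).$$
The corresponding difference of $g$ is of exact order $(k+1)|(k,y)|^{-d}$. Summing over $k$, we find that for large $|x-y|$,
$$G_H(x,y)\ge Q(x,y)\ge\tfrac A2\big(g(x-y)-g(x-\bar y)\big).$$
Since $|x-\bar y|^2=|x-y|^2+4x_1y_1$, this is the required bound. Bounded distances are covered by (F1). ∎

## 7. Proof of Theorem 1

### 7.1 Soft walls

Let $U$ be bounded and open with $|\partial U|=0$, and let $m>0$. Put $\beta_c+t/n^2$ on $E(U_n)$ and $\beta_c-m/n^2$ elsewhere, for $t\in[-m,0]$. At $t=-m$, Proposition 13 identifies the limit. By the resolvent identity and $\kappa=A\mu$, the kernels
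$$A(-\Delta+\kappa m1_{U^c}-\kappa t1_U)^{-1}$$
solve (19) on $U$. They are bounded by $Ag$. By uniqueness they are the limit for every $t$.

Let $J_n^{U,m}$ denote the couplings at $t=0$. Fix distinct $x,y\in U$, and put $x_n=\lfloor nx\rfloor$, $y_n=\lfloor ny\rfloor$. We have shown that
$$n^{d-2}G_{J_n^{U,m}}(x_n,y_n)\to A\,R_{U,m}(x,y),\qquad R_{U,m}=(-\Delta+\kappa m1_{U^c})^{-1}.\tag{20}$$

### 7.2 The case $s=0$

*Upper bound.* By (F1), $G_{\Omega_n}\le G_{J_n^{\Omega,m}}$. By the exterior cone condition, a Brownian path that hits $\Omega^c$ almost surely spends positive time there immediately afterwards. The Feynman–Kac formula therefore gives $R_{\Omega,m}(x,y)\downarrow g_\Omega^0(x,y)$ as $m\to\infty$. Hence
$$\limsup_nn^{d-2}G_{\Omega_n}(x_n,y_n)\le Ag_\Omega^0(x,y).$$

*Lower bound.* Let $U\Subset\Omega$ be a finite union of open cubes containing $x$ and $y$. Take $m$ so large that $\operatorname{dist}_\infty(U,\Omega^c)\ge5m^{-1/4}$. For an edge $e$ with midpoint $z_e$, let $\rho(e)=\operatorname{dist}_\infty(z_e/n,\Omega^c)$.

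For $m\le t\le\beta_cn^2$, let $\tilde J^t=\beta_c$ on $E(U_n)$. Elsewhere let
$$\tilde J^t_e=\beta_c-n^{-2}\min\big\{t,\ \max(m,\rho(e)^{-4})\big\}.$$
At $t=m$ this is $J_n^{U,m}$. At $t=\beta_cn^2$ it vanishes outside $E(\Omega_n)$ for large $n$, because there $\rho(e)\le1/n$.

At time $t>m$, only edges with $\rho(e)\le t^{-1/4}$ are changing. Let $z$ be an endpoint of such an edge, and let $r=\lfloor nt^{-1/4}\rfloor$. Every point of $z+\Lambda_r$ lies within $\ell^\infty$-distance $3nt^{-1/4}$ of $n\Omega^c$. So this box is at distance at least $2r$ from $U_n$, and $\tilde J^t\le\beta_c-t/(81n^2)$ on it. Lemma 5 gives
$$G_{\tilde J^t}(z,x_n)\le Ce^{-ct^{1/4}}[z-x_n]^{2-d},$$
and the same holds for $y_n$. By the Lebowitz bound,
$$-\partial_tG_{\tilde J^t}(x_n,y_n)\le Cn^{-2}e^{-ct^{1/4}}[x_n-y_n]^{4-d}.$$
Integrate in $t$, and use (20) and $R_{U,m}\ge g_U^0$. This gives
$$\liminf_nn^{d-2}G_{\Omega_n}(x_n,y_n)\ge Ag_U^0(x,y)-C|x-y|^{4-d}\int_m^\infty e^{-ct^{1/4}}dt.$$
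Let $m\to\infty$ and then $U\uparrow\Omega$. We conclude that
$$n^{d-2}G_{\Omega_n}(\lfloor nx\rfloor,\lfloor ny\rfloor)\to Ag_\Omega^0(x,y).\tag{21}$$

### 7.3 An upper bound above $\beta_c$

**Lemma 14.** Fix $\bar s>0$. For $\beta_c\le\beta\le\beta_c+\bar s/n^2$ and $x,y\in\Omega_n$,
$$G_{\Omega_n,\beta}(x,y)\le C\big([x-y]^{2-d}+n^{-d}\chi_n(\beta)\big),\qquad\chi_n'(\beta)\le C\big(n^2+\chi_n(\beta)\big)^2,$$
where $C=C(\Omega,\bar s)$.

*Proof.* Consider the matrices $\mathsf G=G_{\Omega_n,\beta}$, $\mathsf G_c=G_{\Omega_n}$ and $\mathsf K=\bar sn^{-2}\mathsf G_c\mathsf N$, indexed by $\Omega_n$. By (6) and its transpose,
$$\mathsf G\le\mathsf G_c+\mathsf K\mathsf G,\qquad\mathsf G\le\mathsf G_c+\mathsf G\mathsf K^{\top}.$$
Iterating each $d$ times, and using $\mathsf G_c\mathsf K^\top=\mathsf K\mathsf G_c$, gives
$$\mathsf G\le\sum_{j<2d}\mathsf K^j\mathsf G_c+\mathsf K^d\,\mathsf G\,(\mathsf K^\top)^d.$$
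Since $\Omega_n$ has diameter $O(n)$, elementary convolution bounds give $\mathsf K^j\mathsf G_c(x,y)\le C[x-y]^{2-d}$. They also give $\mathsf K^j(x,y)\le Cn^{-j}[x-y]^{j-d}$ for $1\le j<d$, and then $\mathsf K^d(x,y)\le Cn^{-d}$. This proves the first bound.

The row sums of $\mathsf G$ are therefore at most $C(n^2+\chi_n)$. The second bound follows from the Lebowitz bound. ∎

### 7.4 All $s<s_*$

Let $X_n(s)=n^{-2}\chi_n(\beta_c+s/n^2)$. Suppose that $0\le s<s_*$ and that $X_n(s)$ is bounded in $n$. This holds for $s=0$.

By Lemma 14, Proposition 12 applies with $U=\Omega$ and zero couplings outside $E(\Omega_n)$, on any interval $[-m,s]$. The kernels $Ag_\Omega^{\kappa t}$ solve (19) and are uniformly $O(|x-y|^{2-d})$ on this interval. By (21) and uniqueness,
$$\Gamma_n^t\to Ag_\Omega^{\kappa t}\quad\text{locally uniformly off the diagonal, for all }t\le s.\tag{22}$$
Dominated convergence gives $X_n(t)\to X(t)$ for these $t$.

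Lemma 14 also gives $X_n'\le C(1+X_n)^2$ on $[0,s_*+1]$. So $X_n$ remains bounded at $s+c/(1+X(s))$, with $c>0$ independent of $s$. Since $X$ is locally bounded on $(-\infty,s_*)$, finitely many such steps reach any $s<s_*$. This proves (22), part (b), and the bound
$$G_{\Omega_n,\,\beta_c+s/n^2}(x,y)\le C_s[x-y]^{2-d}\qquad(s<s_*).\tag{23}$$

*Part (a).* By passing to subsequences, it suffices to treat two cases. If $|x_n-y_n|\ge\varepsilon n$, use (22) and the positivity of $g_\Omega^{\kappa s}$.

If $|x_n-y_n|=o(n)$, apply (6) to a cube of radius $\varepsilon n$ around $x_n$ contained in $\Omega_n$. Since $\varphi_{\beta_c}$ is bounded on cubes,
$$0\le G(x_n,y_n)-G_{\Omega_n}(x_n,y_n)\le Cn^{2-d}.$$
By (6) and (23), changing $\beta_c$ to $\beta$ changes the value by at most $Cn^{-2}[x_n-y_n]^{4-d}$. Both errors are $o(|x_n-y_n|^{2-d})$. Now use $G\sim Ag$, and $g_\Omega^{\kappa s}(x,y)\sim g(x-y)$ near the diagonal.

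*Part (c).* The variances converge by (22) and (23), and odd moments vanish. By the tree bound and (23),
$$n^{-2(d+2)}\sum_{x_1,\dots,x_4\in\Omega_n}|U_4(x_1,\dots,x_4)|\le Cn^{4-d}\to0.$$
By (F5), all moments converge to the Gaussian ones. Joint convergence follows by linearity in $f$. ∎

## 8. Proof of Theorem 3

The function $\chi_n$ is continuous and strictly increasing, from $1$ to order $n^d$. So $\beta_n^*$ is well defined for large $n$.

Fix $\bar s>s_*$ and consider $\beta_c\le\beta\le\beta_c+\bar s/n^2$. By Theorem 1(b), (F1) and (F3),
$$cn^2\le\chi_n(\beta)\le Cn^{d-2}.\tag{24}$$
Let $\mathsf G=G_{\Omega_n,\beta}$, $h(u)=\sum_x\mathsf G(u,x)$ and $\mathcal B=\max_u\sum_x\mathsf G(u,x)^2$. Lemma 14 gives $1\le\mathcal B\le C(1+n^{-d}\chi_n^2)$.

Sum (F6) over $x,y\in\Omega_n$ and $uv\in E(\Omega_n)$. This yields
$$\chi_n'\ge\frac2{|\Omega_n|}\sum_{uv\in E(\Omega_n)}h(u)h(v)-C\mathcal B\,(\chi_n'+\chi_n).$$
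By (F1), $h(v)\ge ch(u)$ along edges, and $h=1$ at isolated vertices. By Cauchy–Schwarz, the first term is at least $c(\chi_n^2-1)$. Hence
$$\chi_n'\ge c\chi_n^2/\mathcal B-C\chi_n\ge c\min(\chi_n^2,n^d)-C\chi_n.$$
By (24) the last term is negligible for large $n$. Together with Lemma 14, we obtain
$$c\min(\chi_n^2,n^d)\le\chi_n'\le C\chi_n^2.\tag{25}$$

Let $s_n=n^2(\beta_n^*-\beta_c)$. Since $n^2=o(n^{d/2})$, Theorem 1(b) gives $\liminf s_n\ge s_*$.

While $\chi_n\le n^{d/2}$, (25) says that $c\le-(1/\chi_n)'\le C$. Integrating from $\beta_c+s/n^2$, with $0\le s<s_*$, gives
$$\min(s_n,\bar s)-s\le C/X_n(s).$$
The first Dirichlet eigenfunction is positive, so $X(s)\to\infty$ as $s\uparrow s_*$. Letting $n\to\infty$ and then $s\uparrow s_*$ proves $s_n\to s_*$.

Integrating $c\le-(1/\chi_n)'\le C$ over $[\beta,\beta_n^*]$ gives the stated estimate for $\beta_c\le\beta\le\beta_n^*$.

For $\beta_n^*\le\beta\le\beta_c+\bar s/n^2$, (25) gives
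$$\chi_n(\beta)\ge n^{d/2}+cn^d(\beta-\beta_n^*).$$
With (24), and since $\bar s$ is arbitrary, this proves $\chi_n(\beta_c+s/n^2)\asymp n^{d-2}$ for $s>s_*$.

Finally, since $n^2\ll n^{d/2}\ll n^{d-2}$, the interval on which $L^{-1}\le n^{-d/2}\chi_n\le L$ lies inside the range considered. On it $\chi_n'\asymp n^d$ by (25), so its length is $\asymp n^{-d/2}$. ∎
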